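\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,bm,enumitem,times}
\usepackage[letterpaper,margin=1.05in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\A}{{\mathbb A}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\pone}{{\mathbb P}^1}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\X}{\mathscr X}
\newcommand{\Y}{\mathscr Y}
\newcommand{\ZZ}{\mathscr Z}
\newcommand{\W}{\mathscr W}
\newcommand{\K}{{\mathbf K}}
\newcommand{\M}{{\mathbf M}}
\newcommand{\bpi}{\bm{\pi}}
\newcommand{\Spc}{\mathrm{Spc}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\SHS}{\mathrm{SH}^{S^1}\!}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Lmot}{\mathrm{L}_{\mathrm{mot}}}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\et}{\text{\'et}}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\Map}{Map}
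\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator*{\colim}{colim}
\renewcommand{\setminus}{\smallsetminus}
\setlist{noitemsep,topsep=2pt}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{remintro}[thmintro]{Remark}
\newtheorem{entry}[theorem]{}
\numberwithin{equation}{section}

\begin{document}
\title{\bf On the optimal range of $\pone$-stabilization\\ in unstable motivic homotopy theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Freudenthal suspension theorem for $\pone$-suspension over every perfect field, integrally, for weakly $S^{p,q}$-cellular motivic spaces in the full range $p>q\ge1$. This removes the hypotheses on the characteristic, the weight and simple connectivity from the theorem of Asok, Bachmann and Hopkins. The proof is a general position argument for framed correspondences. Over any perfect field with a quadratic extension, twisted Whitehead products show that the estimate is optimal for every $(p,q)$, and that the Bachmann--Yakerson conjecture on $\Gm$-stabilization fails in weight one. We also prove Murthy's corank $1$ splitting conjecture in all characteristics.
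\end{abstract}

\begin{footnotesize}
\tableofcontents
\end{footnotesize}

\section{Introduction}
Freudenthal's suspension theorem says that the homotopy groups of an $n$-connective space are stable in degrees below $2n-1$. Whitehead products show that this range cannot be enlarged. For spheres, both facts are visible through the Pontryagin--Thom construction: in low dimensions a framed manifold projects to Euclidean space without double points, and the first double points account for the first unstable classes.

In motivic homotopy theory one stabilizes with respect to $\pone\simeq S^1\wedge\Gm$, and connectivity alone does not control this process. Asok, Bachmann and Hopkins \cite{ABH} found the appropriate replacement. For $S^{p,q}=S^{p-q}\wedge\Gm^{\wedge q}$, they introduced the class $O(S^{p,q})$ of \emph{weakly $S^{p,q}$-cellular} spaces, those that become contractible when $S^{p,q}$ is nullified. They proved that for a pointed space $\X\in O(S^{p,q})$, the fiber of
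\[
s_{\X}:\X\longrightarrow\Omega^{2,1}\Sigma^{2,1}\X
\]
lies in $O(S^{a,2q})$, $a=\min(2p-1,p+2q-1)$, under three hypotheses \cite[Theorem 6.3.1]{ABH}: the characteristic exponent of the perfect base field is invertible on the homotopy sheaves of $\X$; the weight $q$ is at least $2$; and $p-q\ge2$.

These hypotheses come from resolving $\X$ by infinite $\pone$-loop spaces, and ultimately by motivic Eilenberg--Mac Lane spaces. Bachmann and Hopkins \cite{BHop} have recently computed the motives of the latter at the characteristic. One can expect this to dispose of the first hypothesis in the presence of the other two; we do not use their work. The extension to $q=1$ is proposed in \cite[Remark 6.3.2]{ABH}, conditionally on an unpublished statement about transfers. By a different method, we remove all three hypotheses.

\begin{thmintro}[See Theorem~\ref{thm:main}]\label{intro:main}
Let $k$ be a perfect field and $p>q\ge1$. If $\X$ is a pointed motivic space in $O(S^{p,q})$, then the fibers of
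\[
\X\longrightarrow\Omega^{2,1}\Sigma^{2,1}\X\qquad\text{and}\qquad\X\longrightarrow\Omega^\infty\Sigma^\infty\X
\]
lie in $O(S^{a,2q})$, where $a=\min(2p-1,p+2q-1)$.
\end{thmintro}

This is the whole range in which there is something to prove. For $q=0$ the estimate only says that the fiber is $(p-1)$-connective, and for $p=q$ there is no sphere $S^{a,2q}$. Among the spaces now covered are $\mathbb P^n$, the Grassmannians and $BGL_n$, which lie in $O(S^{2,1})$. The conclusion cannot be strengthened either.

\begin{thmintro}[See Theorem~\ref{thm:optimal}]\label{intro:optimal}
Let $k$ be a perfect field and $p>q\ge1$. If $p>2q$, assume that $k$ has a quadratic field extension. If $\fib(s_\X)\in O(S^{a',b'})$ for every pointed $\X\in O(S^{p,q})$, then $O(S^{a,2q})\subset O(S^{a',b'})$.
\end{thmintro}

The term $2p-1$ is forced by the Whitehead product on $S^{p,q}\vee S^{p,q}$. The term $p+2q-1$ is forced by a Galois twist of that product, which survives all simplicial suspensions but is $\pone$-stably trivial.

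\begin{remintro}
Theorem~\ref{intro:optimal} applies to every prime field. We do not decide whether the term $p+2q-1$ is also optimal over quadratically closed fields. Over an imperfect field, Theorem~\ref{intro:main} applies by base change to spaces pulled back from weakly $S^{p,q}$-cellular spaces over a perfect subfield, such as spheres; we claim nothing more there.
\end{remintro}

\subsection*{Applications}
The core of Theorem~\ref{intro:main} is a statement about the $\Gm$-stabilization $\sigma^\infty$ of $S^1$-spectra and its right adjoint $\omega^\infty$. Bachmann and Yakerson conjectured that $\sigma^\infty$ induces an equivalence on the hearts of the categories of $q$-effective spectra for all $q\ge1$ \cite[Conjecture 1.1]{BY}. This is known for $q\ge2$ by work of Bachmann and Feld \cite{Ba,Fe}; see \cite[Theorem 2.2.30]{ABH}. We obtain a range that grows with $q$, and settle the remaining case.

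\begin{thmintro}[See Theorem~\ref{thm:stable} and Corollary~\ref{cor:weightone}]\label{intro:stable}
Let $k$ be a perfect field and $q\ge1$. If $E$ is a connective, $q$-effective $S^1$-spectrum, then the cofiber of $E\to\omega^\infty\sigma^\infty E$ is $q$-connective and $2q$-effective. If $l/k$ is a quadratic field extension and $E=\Sigma^\infty_{S^1}\Gm\wedge\Spec(l)_+$, then this map is not injective on $\bpi_0$. Hence the Bachmann--Yakerson conjecture is false for $q=1$.
\end{thmintro}

Thus the route to weight one proposed in \cite{ABH} is not available (see Remark~\ref{rem:real}), although its conclusion is true.

The principal application in \cite{ABH} is Murthy's splitting conjecture in characteristic $0$. Asok and Fasel had treated threefolds and fourfolds in characteristic different from $2$ \cite{AF1,AF2}. We prove the general case.

\begin{thmintro}[See Theorem~\ref{thm:murthy}]\label{intro:murthy}
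Let $X$ be a smooth affine variety of dimension $d+1\ge2$ over an algebraically closed field of any characteristic. A rank $d$ vector bundle $\mathscr E$ on $X$ has a trivial rank $1$ summand if and only if $c_d(\mathscr E)=0$ in $CH^d(X)$.
\end{thmintro}

Here the observation is that the secondary obstruction of \cite{AF2} vanishes as soon as one homotopy group of $\A^d\setminus0$ is torsion. That fact is due to Asok, Fasel and Hopkins \cite{AFH1}, so the proof turns out not to require a suspension theorem.

\subsection*{Overview of the proof}
First, we treat $\X=S^{2q,q}\wedge Y_+$ with $Y$ smooth. By a theorem of Garkusha and Panin \cite{GP}, the space $\Omega^\infty\Sigma^\infty\X$ is modeled by Voevodsky's framed correspondences. These are families of finite subschemes of $\A^n$ cut out by $n+q$ equations. After a general affine-linear perturbation of the equations, the fibers of length at least $2$ occur in codimension $2q$. We make this perturbation functorial, which turns the dimension count into a weak cellular estimate. Correspondences with fibers of length at most $1$ can be linearized, and are then described by a Thom space over a Stiefel variety.

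The topological model for this step is the filtration by multiple points \cite{KS}. The closest motivic precedent is the use of framed correspondences by Bachmann and Elmanto \cite{BE} to prove effectivity statements.

Second, we pass to $S^1$-spectra. There $\omega^\infty\sigma^\infty$ preserves colimits, so the estimate for generators gives the estimate for all objects. No Postnikov or slice tower is needed.

Third, we compare spaces with $S^1$-spectra. For simply connected spaces this is done in \cite{ABH}. For connected spaces we combine birational localization and Ganea's fiber sequence with the Blakers--Massey theorem of \cite{ABFJ}, which extends work of Chach\'olski \cite{Cha}.

Optimality is detected with the norm functors of Bachmann and Hoyois \cite{BHoy}, by an argument modeled on passage to fixed points in equivariant topology.

\subsection*{Notation and conventions}
Throughout, $k$ is a perfect field. We follow the notation of \cite{ABH} and the numbering of its arXiv version. Thus $\Spc(k)$ is the $\infty$-category of $\A^1$-invariant Nisnevich sheaves of spaces on $\Sm_k$, with localization functor $\Lmot$, and there are adjunctions
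\[
\Sigma^\infty_{S^1}:\Spc(k)_*\rightleftarrows\SHS(k):\Omega^\infty_{S^1},\qquad
\sigma^\infty:\SHS(k)\rightleftarrows\SH(k):\omega^\infty
\]
with composite $(\Sigma^\infty,\Omega^\infty)$. We put $Q=\Omega^\infty\Sigma^\infty$ and $Q_{S^1}=\Omega^\infty_{S^1}\Sigma^\infty_{S^1}$. We write $T^q$ for the sheaf $\A^q/(\A^q\setminus0)\simeq S^{2q,q}$, and $l_+$ for $\Spec(l)_+$.

An object is $n$-connective if its homotopy sheaves $\bpi_i$ vanish for $i<n$. The $j$-fold contraction of a sheaf $\M$ is $\M_{-j}$. Presheaves are extended to essentially smooth schemes by continuity. A Nisnevich sheaf is determined by its restriction to smooth affine schemes, and we use this freely.

\section{Preliminaries on weak cellularity and framed correspondences}
In this section, we collect the results that we take from \cite{ABH} and \cite{GP}. None of them involves inverting the characteristic.

\subsection{Weak cellularity and nullity}
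\begin{entry}[Unstable cellular classes]\label{par:calculus}
Let $p\ge q\ge0$. A motivic space is \emph{$S^{p,q}$-null} if it is local for the projections $S^{p,q}\times U\to U$, $U\in\Sm_k$. The corresponding localization $\mathrm L^{p,q}$ preserves finite products. A presheaf $\X$ lies in $O(S^{p,q})$ if $\mathrm L^{p,q}\Lmot\X=*$. For pointed $\X$, this means that $\Map_*(\X,\W)=*$ for all pointed $S^{p,q}$-null $\W$. We use the following facts about pointed objects.
\begin{enumerate}[label=(W\arabic*)]
\item The class $O(S^{p,q})$ contains $S^{p,q}\wedge\ZZ$ for all $\ZZ$. It is closed under colimits, retracts and cofiber extensions, and it contains $O(S^{p',q'})$ if $q'\ge q$ and $p'-q'\ge p-q$ \cite[3.1.6--3.1.13]{ABH}.
\item If $\Y\in O(S^{p,q})$ is connected and $S^{p,q}\wedge\ZZ\in O(S^{p',q'})$, then $\Y\wedge\ZZ\in O(S^{p',q'})$. Indeed, $\Y$ becomes contractible after successively coning off maps from spaces $\Sigma^iS^{p,q}\wedge U_+$ \cite[Construction 3.1.17]{ABH}. After smashing with $\ZZ$, each step is an $\mathrm L^{p',q'}$-equivalence.
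\item If $\mathscr F\to\mathscr E\to\mathscr B$ is a fiber sequence of Nisnevich sheaves with $\mathscr B$ connected and $\mathscr F,\mathscr B\in O(S^{p,q})$, then $\mathscr E\in O(S^{p,q})$. As in \cite[Proposition 3.1.23]{ABH}, this holds because $\mathscr E\to\mathscr B$ is the colimit of the projections $\mathscr F\times(\Omega\mathscr B)^\bullet\to(\Omega\mathscr B)^\bullet$.
\item If $\X\in O(S^{p,q})$ is a motivic space with $p-q\ge2$ and $q\ge1$, then $\Omega\X\in O(S^{p-1,q})$ and $\Omega^{2,1}\X\in O(S^{p-2,q-1})$ \cite[Proposition 4.2.1]{ABH}.
\end{enumerate}
\end{entry}

\begin{entry}[Stable cellular classes]\label{par:stable}
For $p\in\Z$ and $q\ge0$, the class $O(S^{p,q})\subset\SHS(k)$ is generated under colimits and extensions by the spectra $\Sigma^{p,q}\Sigma^\infty_{S^1}Y_+$ with $Y$ smooth and affine. It is the non-negative part of a $t$-structure, and consists of the $q$-effective, $(p-q)$-connective spectra \cite[3.2.4, 3.2.7]{ABH}.

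The functors $\Sigma^\infty_{S^1}$, $\Omega^\infty_{S^1}$ and $\omega^\infty\sigma^\infty$ preserve the classes $O(S^{p,q})$, $p\ge q$ \cite[Proposition 3.2.12]{ABH}. The functor $\Omega^\infty_{S^1}$ preserves sifted colimits of connective spectra \cite[Proposition 2.2.7]{ABH}. The functor $\omega^\infty$ preserves all colimits, since $\sigma^\infty$ preserves compact objects.
\end{entry}

\begin{lem}\label{lem:purity}
If $U$ is smooth and $D\subset U$ is closed of codimension $\ge c$, then $U/(U\setminus D)\in O(S^{2c,c})$.
\end{lem}
\begin{proof}
Since $k$ is perfect, $D$ has a stratification by smooth schemes. By homotopy purity, $U/(U\setminus D)$ is an iterated cofiber extension of Thom spaces of vector bundles of rank $\ge c$. These lie in $O(S^{2c,c})$ by \cite[Example 3.3.3]{ABH}.
\end{proof}

The next fact is stated in the introduction to \cite{ABH}. Since we apply it to spaces not known in advance to be connected, we include a proof. The gluing step is taken from \cite[\S3]{Cho}.

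\begin{lem}\label{lem:connected}
If $p>q$, then every pointed motivic space $\X\in O(S^{p,q})$ is $(p-q)$-connective.
\end{lem}
\begin{proof}
By \cite[Lemma 3.1.19]{ABH}, it suffices to show that $\X$ is connected. By \cite[Lemma 6.1.3]{Mo2}, it is enough that $\pi_0\X(K)=*$ for all finitely generated fields $K/k$. Let $\mathbf P$ be the image sheaf of $\bpi_0\X$ in the Nisnevich sheaf $U\mapsto\prod_{u\in U}\pi_0\X(k(u))$. Then $\mathbf P(K)=\pi_0\X(K)$.

A section of $\mathbf P$ over $\A^1_K$ lifts to $\X$ over a dense open subset, and over the henselizations at the finitely many remaining points. These lifts are homotopic over the fraction fields of the henselizations. By Nisnevich descent they glue to a point of $\X(\A^1_K)\simeq\X(K)$, so the section is constant.

Applying this to the fibers of $\A^1_U\to U$ shows that $\mathbf P$ is $\A^1$-invariant. As $S^{p,q}$ is connected, the sheaf of sets $\mathbf P$ is $S^{p,q}$-null. Hence $\X\to\mathbf P$ is constant and $\mathbf P=*$.
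\end{proof}

In particular, by (W3), if $p>q$ then the maps of pointed motivic spaces with fiber in $O(S^{p,q})$ are closed under composition.

\subsection{Framed correspondences}
\begin{entry}\label{par:framed}
Fix $q\ge1$ and $Y\in\Sm_k$. For $n\ge0$, let $F_n(U)$ be the set of level $n$ framed correspondences from $U$ to $T^q\wedge Y_+$ \cite[\S2]{GP}. An element is represented by $s=(Z,N,\varphi,g)$, where
\begin{itemize}
\item $Z\subset\A^n_U$ is a closed subset, finite over $U$, called the \emph{support};
\item $N\to\A^n_U$ is an \'etale neighborhood of $Z$;
\item $\varphi:N\to\A^{n+q}$ and $g:N\to Y$ are morphisms, with $\varphi^{-1}(0)=Z$ as sets.
\end{itemize}
Two representatives are identified if they agree on a common refinement of their neighborhoods. If $U$ is affine, then $N$ may be taken affine \cite[\S A.1]{EHKSY}.

We always give $Z$ the scheme structure of $\varphi^{-1}(0)$. It is then a closed subscheme of $\A^n_U$, because $N\to\A^n_U$ is an isomorphism over every thickening of $Z_{\mathrm{red}}$. We write $x=(x_1,\dots,x_n)$ for the coordinates on $\A^n$ and for their pullbacks to $N$.

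Each $F_n$ is a Nisnevich sheaf, pointed by $Z=\emptyset$, and $F_0=T^q\wedge Y_+$ \cite[\S\S2--3]{GP}. Adding the coordinate $x_{n+1}$, and inserting it as the $(n+1)$-st equation, defines a map $F_n\to F_{n+1}$. In particular, $F_0\to F_n$ replaces $\varphi$ by $(x,\varphi)$.
\end{entry}

\begin{theorem}[Garkusha--Panin]\label{thm:GP}
If $k$ is infinite and perfect and $q\ge1$, then there is an equivalence $\Lmot\colim_nF_n\simeq Q(T^q\wedge Y_+)$ under $T^q\wedge Y_+$.
\end{theorem}
\begin{proof}
By \cite[Theorem 4.1]{GP}, as $q$ varies, the sheafified singular constructions on $\colim_nF_n$ form a $\pone$-spectrum that is a motivic $\Omega$-spectrum in positive degrees. Moreover, the canonical map from $\Sigma^\infty Y_+$ to it is a stable equivalence. Early versions of \cite{GP} exclude characteristic $2$ because of one excision theorem, which was proved in all characteristics in \cite{DP}.
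\end{proof}

\section{Weak cellularity and simplicial suspension}
In this section, we estimate the fiber of $\X\to Q_{S^1}\X$. For $p-q\ge2$, the estimate follows from \cite[Proposition 4.3.3]{ABH}. The new case is $p-q=1$, where $\bpi_1\X$ need not be nilpotent. In that case the estimate includes surjectivity of the Hurewicz map on $\bpi_1\X$, which Du has recently proved for all connected spaces \cite{Du}; our argument is independent of his.

\subsection{Loop spaces of connected spaces}
\begin{lem}\label{lem:join}
Let $\ZZ$ be pointed and $p>q$. If $\Sigma\ZZ\in O(S^{p,q})$, then $\Sigma\ZZ\wedge\ZZ\in O(S^{2p-1,2q})$.
\end{lem}
\begin{proof}
By (W2), the space $S^{p,q}\wedge\ZZ\simeq\Sigma\ZZ\wedge S^{p-1,q}$ lies in $O(S^{2p-1,2q})$. Now apply (W2) again.
\end{proof}

\begin{proposition}\label{prop:sigmaomega}
If $p>q\ge1$ and $\X\in O(S^{p,q})$ is a pointed motivic space, then $\Sigma\Omega\X\in O(S^{p,q})$.
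\end{proposition}
\begin{proof}
For $p-q\ge2$, use (W4) and (W2). Assume from now on that $p=q+1$.

\medskip\noindent{\bf Step 1.} (Weight one) We show that $\Sigma\Omega\X\in O(S^{2,1})$. Call a presheaf \emph{birational} if it is $\A^1$-invariant, sends finite coproducts to products, and inverts dense open immersions. Such a presheaf sends Nisnevich squares to cartesian squares, so it is a motivic space. It is $S^{2,1}$-null, because $\A^1$ is dense in $\pone$.

Birational presheaves are closed under sifted colimits of presheaves. The localization $\mathrm L_b$ onto them preserves finite products, since the maps being inverted are stable under products with smooth schemes.

Thus $\mathscr G=\mathrm L_b\Omega\X$ is a group object whose presheaf bar construction $B\mathscr G$ is birational. Since $\X$ is connected, the homomorphism $\Omega\X\to\mathscr G$ is obtained by looping a pointed map $\X\to B\mathscr G$. This map is null because $\X\in O(S^{2,1})$. So the localization map $\Omega\X\to\mathrm L_b\Omega\X$ is null, whence $\mathrm L_b\Omega\X=*$.

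Let $\W$ be pointed and $S^{2,1}$-null. For a dense open $U'\subset U$, the fiber of $\W(U)\to\W(U')$ over the base point is contractible by Lemma~\ref{lem:purity}. Hence $\Omega\W$ is birational, and
\[
\Map_*(\Sigma\Omega\X,\W)=\Map_*(\Omega\X,\Omega\W)=*.
\]

\noindent{\bf Step 2.} (Doubling the weight) Suppose that $\Sigma\Omega\X\in O(S^{j+1,j})$ with $1\le j<q$. In Nisnevich sheaves we have Ganea's fiber sequence (see \cite{DH})
\[
\Sigma\Omega\X\wedge\Omega\X\longrightarrow\Sigma\Omega\X\longrightarrow\X .
\]
Its fiber lies in $O(S^{2j+1,2j})$ by Lemma~\ref{lem:join}. By (W3), we get $\Sigma\Omega\X\in O(S^{j'+1,j'})$ for $j'=\min(2j,q)>j$. We conclude by induction.
\end{proof}

\subsection{The simplicial suspension theorem}
\begin{entry}[A modality]\label{par:modality}
Let $S$ be one of the spheres $S^{p,q}$. On the $\infty$-topos of Nisnevich sheaves, consider the factorization system generated by the projections $\A^1\times U\to U$ and $S\times U\to U$. It is a nullification, hence a \emph{modality}: its left class $\mathcal L$ is stable under base change \cite[\S3]{ABFJ}. Like any left class, $\mathcal L$ is closed under composition and colimits. It has three further properties.
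\begin{enumerate}
\item A map $\ZZ\to*$ lies in $\mathcal L$ if and only if $\ZZ\in O(S)$. This holds by definition.
\item The map $\ZZ\to\Lmot\ZZ$ lies in $\mathcal L$. Indeed, it is the left factor of $\ZZ\to*$ for the system generated by the maps $\A^1\times U\to U$ alone.
\item A map to a pointed connected sheaf lies in $\mathcal L$ if its fiber lies in $O(S)$. This follows from the colimit presentation in (W3).
\end{enumerate}
\end{entry}

\begin{theorem}\label{thm:S1}
If $p>q\ge1$ and $\X\in O(S^{p,q})$ is a pointed motivic space, then the fibers of $\X\to\Omega\Sigma\X$ and $\X\to Q_{S^1}\X$ lie in $O(S^{2p-1,2q})$.
\end{theorem}
\begin{proof}
Take $S=S^{2p-1,2q}$ in Paragraph~\ref{par:modality}, and write $\Sigma_{\mathrm{Nis}}$ for suspension of sheaves. Apply the generalized Blakers--Massey theorem \cite[Theorem 4.1.1]{ABFJ} to the pushout of $*\leftarrow\X\to*$. It says that $\X\to\Omega\Sigma_{\mathrm{Nis}}\X$ lies in $\mathcal L$ provided that the pushout product over $\X$ of the two diagonals,
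\[
\X^2\amalg_{\X}\X^2\longrightarrow\X^3,
\]
lies in $\mathcal L$. This map has connected target, and its fiber is the join $\Omega\X*\Omega\X\simeq\Sigma\Omega\X\wedge\Omega\X$. By Proposition~\ref{prop:sigmaomega} and Lemma~\ref{lem:join}, the join lies in $O(S)$. So the condition holds.

Since $\Sigma_{\mathrm{Nis}}\X$ is simply connected, $\Lmot\Omega\Sigma_{\mathrm{Nis}}\X\simeq\Omega\Sigma\X$ \cite[Theorem 6.46]{Mo3}. Hence $\X\to\Omega\Sigma\X$ lies in $\mathcal L$. By base change, its fiber lies in $O(S)$.

Apply this to $\Sigma^i\X\in O(S^{p+i,q})$ and use (W4). We find that the fiber of $\Omega^i\Sigma^i\X\to\Omega^{i+1}\Sigma^{i+1}\X$ lies in $O(S^{2p+i-1,2q})\subset O(S)$. The second assertion follows by composing these maps and passing to the filtered colimit.
\end{proof}

\section{Geometry of framed correspondences}
In this section, we estimate the cofiber of $F_0\to F_n$ by splitting it into two parts. We keep the notation of Paragraph~\ref{par:framed} and fix $n\ge1$.

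\subsection{Moving the multiple points}
\begin{entry}[Multiple points]
For $s\in F_n(U)$ with support $Z$, put
\[
D_s=\{u\in U:\dim_{k(u)}\mathscr O(Z_u)\ge2\}.
\]
This subset is closed, and its formation commutes with base change. Let $F_n^\circ\subset F_n$ be the subsheaf of those $s$ with $D_s=\emptyset$. By Nakayama's lemma, this condition says that $Z\to U$ is a closed immersion. We have $F_0\subset F_n^\circ$ and $U\times_{F_n}F_n^\circ=U\setminus D_s$.
\end{entry}

The set $D_s$ may be all of $U$. We therefore embed $s$ in a larger family, in a way that involves no choices.

\begin{construction}[Unfolding]\label{cons:unfolding}
Let $P$ be the affine space of affine-linear maps $\ell:\A^n\to\A^{n+q}$. For smooth affine $U$, let $U^\sharp=\Spec\Lambda$ be the henselization of $U\times P$ along $U\times0$, and let $I\subset\Lambda$ be the ideal of $U\times0$. We regard $U^\sharp$ as the pro-object of affine \'etale neighborhoods of $U\times0$. It is functorial in $U$. Every $s\in F_n(U)$ has an extension $s^\sharp\in F_n(U^\sharp)$, natural in $(U,s)$, with equations $\varphi+\ell(x)$.
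\end{construction}
\begin{proof}
Write $s=(Z,N,\varphi,g)$ with $N$ affine. Let $\widetilde Z\subset N\times_UU^\sharp$ be the zero scheme of $\varphi+\ell(x)$. It is affine of finite type over $\Lambda$, and its reduction modulo $I$ is the finite $U$-scheme $Z$. By Zariski's main theorem and lifting of idempotents \cite[Tags 09XH, 09XI]{Stacks}, there is a decomposition
\[
\widetilde Z=Z^\sharp\amalg Z'
\]
with $Z^\sharp$ finite over $\Lambda$ and $Z'$ empty modulo $I$. A finite $\Lambda$-scheme that is empty modulo $I$ is empty. So the decomposition is unique, and therefore compatible with base change in $U$.

The map $\Lambda[x]\to\mathscr O(Z^\sharp)$ is surjective modulo $I$, hence surjective by Nakayama's lemma. Thus $Z^\sharp$ is a closed subscheme of $\A^n_\Lambda$. Its preimage in the separated \'etale $\A^n_\Lambda$-scheme $N\times_UU^\sharp$ has the form $Z^\sharp\amalg Z''$. Removing $Z'$ and $Z''$ leaves an \'etale neighborhood $N^\sharp$ of $Z^\sharp$, and we put
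\[
s^\sharp=(Z^\sharp,N^\sharp,\varphi+\ell(x),g).
\]
These data are finitely presented, so they descend to an \'etale neighborhood of $U\times0$. They restrict to $s$ on $U\times0$.

Refining $N$ replaces $Z^\sharp$ by a finite \'etale $Z^\sharp$-scheme whose structure map is an isomorphism modulo $I$, hence an isomorphism. So $s^\sharp$ depends only on $s$. Naturality follows from compatibility with base change.
\end{proof}

\begin{lem}[General position]\label{lem:general}
On every sufficiently small affine \'etale neighborhood $U'$ of $U\times0$ in $U\times P$, the section $s^\sharp$ is represented by some $s'\in F_n(U')$ for which $D_{s'}$ has codimension $\ge2q$.
\end{lem}
\begin{proof}
We may assume that $U$ is connected. For small $U'$, the support of $s'$ is an open subscheme of the zero scheme of $\varphi+\ell(x)$ in $N\times_UU'$. A geometric fiber of length $\ge2$ contains either two points with different coordinates $x$, or a nonzero tangent vector. So the image of $D_{s'}$ in $U\times P$ is contained in the union of the images of
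\begin{align*}
B_1&=\{(y_1,y_2,\ell)\in(N\times_UN)\times P:\ x(y_1)\ne x(y_2),\ \ \ell(x(y_i))=-\varphi(y_i)\text{ for }i=1,2\},\\
B_2&=\{(y,[v],\ell)\in N\times\mathbb P^{n-1}\times P:\ \ell(x(y))=-\varphi(y),\ \ d\ell(v)=-(d\varphi)_y(v)\}.
\end{align*}
Here $d$ is the differential relative to $U$.

An affine-linear map can take arbitrary values at two distinct points. It can also take an arbitrary value at one point, with an arbitrary derivative in a given direction. So in each case we impose $2(n+q)$ independent affine-linear conditions on $\ell$. The remaining data vary in dimension at most $\dim U+2n$. Hence $\dim B_i\le\dim(U\times P)-2q$. Since $U'\to U\times P$ is \'etale, the lemma follows.
\end{proof}

\begin{proposition}\label{prop:multiple}
We have $F_n/F_n^\circ\in O(S^{4q,2q})$.
\end{proposition}
\begin{proof}
Let $\W$ be a pointed $S^{4q,2q}$-null space. Let $\mathcal C$ be the category of pairs $c=(U,s)$ with $U$ smooth affine and $s\in F_n(U)$. Define a presheaf on $\mathcal C$ by
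\[
G(U,s)=\fib\bigl(\W(U)\to\W(U\setminus D_s)\bigr).
\]
We have $F_n=\colim_{\mathcal C}U$ and, by universality of colimits, $F_n^\circ=\colim_{\mathcal C}(U\setminus D_s)$. Therefore
\[
\Gamma:=\Map_*(F_n/F_n^\circ,\W)\simeq\lim_{c\in\mathcal C^{\mathrm{op}}}G(c).
\]

Extend $G$ to $\mathrm{Pro}(\mathcal C)$ by filtered colimits. The limit cone is a map from the constant presheaf $\Gamma$ to $G$. It extends as well, because the extension of a constant presheaf is constant. Construction~\ref{cons:unfolding} provides a functor $c\mapsto c^\sharp$ from $\mathcal C$ to $\mathrm{Pro}(\mathcal C)$ and a natural map $c\to c^\sharp$. So the limit cone factors, naturally in $c$, as
\[
\Gamma\longrightarrow G(c^\sharp)\longrightarrow G(c).
\]
By Lemmas~\ref{lem:general} and~\ref{lem:purity}, each $G(c^\sharp)$ is contractible. Taking the limit over $c$, we see that the identity of $\Gamma$ factors through a contractible space. Thus $\Gamma=*$.
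\end{proof}

\subsection{Linearization}
\begin{entry}[Linear correspondences]
Let $V$ be the variety of injective linear maps $A:\A^n\to\A^{n+q}$, pointed by $A_0(x)=(x,0)$. Put
\[
M=V\times\A^{n+q}\times Y,\qquad M_0=\{(A,b,y):b\in\operatorname{im}A\},\qquad F_n^{\lin}=M/(M\setminus M_0).
\]
The equations $Ax+b$ and the map $y$ define a section of $F_n^\circ$ over $M$, with support isomorphic to $M_0$. It induces a map $\iota:F_n^{\lin}\to F_n^\circ$. The inclusion $F_0\to F_n^\circ$ factors through $\iota$, by taking $A=A_0$ and $b\in0\times\A^q$.
\end{entry}

The next argument is in the spirit of the comparisons between different kinds of framings in \cite[\S2]{EHKSY}.

\begin{lem}\label{lem:linearize}
In $\Spc(k)_*$, the space $F_n^\circ/F_0$ is a retract of $F_n^{\lin}/F_0$.
\end{lem}
\begin{proof}
We work with presheaves on smooth affine schemes.

\medskip\noindent{\bf Step 1.} (Choosing a center) A \emph{center} for $s\in F_n^\circ(U)$ is a map $z:U\to\A^n$ whose graph contains the support $Z$ as a subscheme. Centers exist, because $Z\to U$ is a closed immersion of affine schemes. Let $\widetilde F$ be the presheaf of pairs $(s,z)$. It contains $F_0$, with $z=0$.

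The projection $\pi:\widetilde F\to F_n^\circ$ is a motivic equivalence. Indeed, its base change along any $U\to F_n^\circ$ has a section $z_0$, onto which it contracts by the homotopy $tz+(1-t)z_0$. Now use universality of colimits.

\medskip\noindent{\bf Step 2.} (Taylor expansion) Let $(s,z)\in\widetilde F(U)$, with $s=(Z,N,\varphi,g)$. Pulling $N$ back along the graph of $z$ gives an \'etale neighborhood $N_z$ of $Z$ in $U$. Write $\varphi(z)$, $A$ and $g(z)$ for the restrictions of $\varphi$, $d\varphi$ and $g$ to $N_z$. Since $Z\to U$ is unramified, $A$ is injective along $Z$. On $\A^n\times N_z$, put
\[
\varphi^{\lin}=\varphi(z)+A(x-z).
\]

Pass to a small common refinement of $N$ and $\A^n\times N_z$, and let $J=(\varphi)$ be the ideal of $Z$ there. The components of $x-z$ lie in $J$. The components of $\varphi-\varphi^{\lin}$ lie in $(x-z)^2\subset J^2$. By Nakayama's lemma, the components of
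\[
\varphi_t=\varphi^{\lin}+t(\varphi-\varphi^{\lin})
\]
generate the ideal of $Z\times\A^1$ in a neighborhood of $Z\times\A^1$.

Shrink $N_z$ so that $A$ is injective everywhere. The zero scheme of $\varphi^{\lin}$ then embeds as a closed subscheme of $N_z$. By the case $t=0$ above, it contains $Z$ as an open and closed subscheme. Shrinking again, we may assume that it equals $Z$. Then $Z$ is the preimage of $M_0$ under
\[
(A,\ \varphi(z)-Az,\ g(z)):N_z\longrightarrow M .
\]
This map glues with the base point on $U\setminus Z$ to a section $\tau(s,z)\in F_n^{\lin}(U)$, which does not depend on the choice of neighborhoods. We obtain a map $\tau:\widetilde F\to F_n^{\lin}$ under $F_0$.

\medskip\noindent{\bf Step 3.} (The homotopy) The map $\A^n_U\times\A^1\to\A^n_U$, $(x,t)\mapsto z+t(x-z)$, restricts to the projection on $Z\times\A^1$. Hence $g_t=g(z+t(x-z))$ is defined on an \'etale neighborhood of $Z\times\A^1$. The germs $(\varphi_t,g_t)$ define an element of $F_n^\circ(U\times\A^1)$ with support $Z\times\A^1$, naturally in $(s,z)$.

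This is a homotopy from $\iota\tau$ to $\pi$, and it is constant on $F_0$. Thus the equivalence $\widetilde F/F_0\to F_n^\circ/F_0$ factors through $F_n^{\lin}/F_0$ up to homotopy.
\end{proof}

\begin{lem}\label{lem:stiefel}
We have $F_n^{\lin}/F_0\in O(S^{4q+1,2q+1})$.
\end{lem}
\begin{proof}
Let $\nu$ be the rank $q$ bundle $\operatorname{coker}A$ on $V$. The map $M\to\nu\times Y$ is an affine space bundle, and $M_0$ is the preimage of the zero section. So $F_n^{\lin}\simeq\mathrm{Th}(\nu)\wedge Y_+$, with $F_0$ corresponding to the fiber over $A_0$.

Let $\SL_q\subset\SL_{n+q}$ act on the last $q$ coordinates. The orbit map $\SL_{n+q}/\SL_q\to V$ is a Zariski locally trivial affine space bundle. It pulls $\nu$ back to the bundle associated with the standard representation of $\SL_q$. Since $\SL_q$-torsors are Zariski locally trivial, $\mathrm{Th}(\nu)$ is the bar construction $(\SL_{n+q})_+\wedge_{\SL_q}T^q$. The fiber over $A_0$ is $(\SL_q)_+\wedge_{\SL_q}T^q$. Therefore
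\[
F_n^{\lin}/F_0\simeq\colim_{[i]\in\Delta^{\mathrm{op}}}\ \cof(\SL_q\to\SL_{n+q})\wedge(\SL_q^{\,i}\times Y)_+\wedge T^q .
\]

For $j\ge2$ there is a motivic fiber sequence $\SL_{j-1}\to\SL_j\to S^{2j-1,j}$ \cite{AHW2}. Its base is the suspension of $S^{2j-2,j}$. By universality of colimits, $\SL_j$ is the pushout of two maps $S^{2j-2,j}\times\SL_{j-1}\to\SL_{j-1}$, each equivalent to the projection. So
\[
\cof(\SL_{j-1}\to\SL_j)\simeq S^{2j-1,j}\wedge(\SL_{j-1})_+ .
\]
Each term of the colimit is thus an iterated cofiber extension of spaces of the form $S^{2j-1+2q,\,j+q}\wedge\ZZ$ with $j\ge q+1$. We conclude by (W1).
\end{proof}

\subsection{Cellularity of the cofiber of the unit map}
\begin{theorem}\label{thm:geometric}
If $k$ is infinite, $q\ge1$ and $Y\in\Sm_k$, then
\[
\cof\bigl(T^q\wedge Y_+\to Q(T^q\wedge Y_+)\bigr)\in O(S^{4q,2q}).
\]
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:GP}, the cofiber is $\colim_nF_n/F_0$. Consider the cofiber sequence
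\[
F_n^\circ/F_0\longrightarrow F_n/F_0\longrightarrow F_n/F_n^\circ .
\]
The first term lies in $O(S^{4q,2q})$ by Lemmas~\ref{lem:linearize} and~\ref{lem:stiefel}, and the last by Proposition~\ref{prop:multiple}. Now apply (W1).
\end{proof}

\section{Weak cellular estimates for stabilization}
In this section, we deduce the suspension theorem, first for $S^1$-spectra and then for spaces. We then show that it is optimal.

\subsection{From $S^1$-spectra to $\pone$-spectra}
For $E\in\SHS(k)$, put $C(E)=\cof(E\to\omega^\infty\sigma^\infty E)$.

\begin{theorem}\label{thm:stable}
Let $p\in\Z$ and $q\ge1$. If $E\in\SHS(k)$ lies in $O(S^{p,q})$, then $C(E)\in O(S^{p+2q,2q})$.
\end{theorem}
\begin{proof}
The functor $C$ is exact and preserves colimits. So we may assume that $p=2q$ and $E=\Sigma^\infty_{S^1}\X$, where $\X=T^q\wedge Y_+$.

\medskip\noindent{\bf Step 1.} (Infinite fields) For a pointed simplicial set $K$, put $\mathscr D(K)=\cof(K\wedge\X\to Q(K\wedge\X))$. If $K$ is a finite pointed set, then $\mathscr D(K)\in O(S^{4q,2q})$ by Theorem~\ref{thm:geometric}, applied to a disjoint union of copies of $Y$.

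We have $Q(K\wedge\X)=\Omega^\infty_{S^1}(K\wedge\omega^\infty\sigma^\infty E)$, so $\mathscr D$ preserves sifted colimits by Paragraph~\ref{par:stable}. Take $K=\Delta^m/\partial\Delta^m$, for which $K_j=*$ when $j<m$. Then $\mathscr D(S^m)$ is the realization of $\mathscr D(K_\bullet)$. The skeletal filtration of the underlying semi-simplicial object has quotients $\Sigma^j\mathscr D(K_j)$, which vanish for $j<m$. Hence $\mathscr D(S^m)\in O(S^{4q+m,2q})$.

The $m$-th space of the spectrum $\omega^\infty\sigma^\infty E$ is $Q(\Sigma^m\X)$. Consequently
\[
C(E)\simeq\colim_m\Sigma^{-m}\Sigma^\infty_{S^1}\mathscr D(S^m)\in O(S^{4q,2q}).
\]

\noindent{\bf Step 2.} (Finite fields) Let $H$ be the negative part of $C(E)$ for the $t$-structure defined by $O(S^{4q,2q})$. We must show that $H=0$. By Paragraph~\ref{par:stable}, the spectrum $C(E)$ is $1$-effective, and hence so is $H$. It therefore suffices to show that every map
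\[
\alpha:\Sigma^i\Sigma^\infty_{S^1}\pone\wedge U_+\longrightarrow H,\qquad i\in\Z,\ U\in\Sm_k,
\]
is zero.

By continuity, the formation of $H$ commutes with algebraic extensions of $k$ \cite[2.2.10, 3.1.14]{ABH}. By Step 1, $H$ vanishes over the $\Z_2$-extension and over the $\Z_3$-extension of $k$. So $\alpha$ vanishes over two finite extensions of coprime degrees.

Let $l$ be one of them, and choose a closed point $y\in\A^1$ with residue field $l$. The composite
\[
\pone\longrightarrow\pone/(\pone\setminus y)\simeq\pone\wedge l_+\longrightarrow\pone
\]
annihilates $\alpha$. It is an element of rank $[l:k]$ in $\mathrm{End}(\Sigma^\infty_{S^1}\pone)=GW(k)$ \cite[Corollary 6.43]{Mo3}. So the annihilator of $\alpha$ in $GW(k)$ contains an element of rank $1$. Since $k$ is finite, the fundamental ideal is nilpotent and this element is a unit. Thus $\alpha=0$.
\end{proof}

\subsection{The main result}
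\begin{theorem}[The $\pone$-suspension theorem]\label{thm:main}
Let $k$ be a perfect field, $p>q\ge1$, and $a=\min(2p-1,p+2q-1)$. If $\X\in O(S^{p,q})$ is a pointed motivic space, then the fibers of $\X\to Q\X$ and of $\X\to\Omega^{2n,n}\Sigma^{2n,n}\X$, $n\ge1$, lie in $O(S^{a,2q})$.
\end{theorem}
\begin{proof}
Note that $a-2q\ge1$. Put $\Phi(\X)=\fib(\X\to Q\X)$, and factor the unit map as
\[
\X\longrightarrow Q_{S^1}\X\longrightarrow Q\X .
\]
The first map has fiber in $O(S^{2p-1,2q})$ by Theorem~\ref{thm:S1}. The second has fiber $\Omega^\infty_{S^1}\Sigma^{-1}C(\Sigma^\infty_{S^1}\X)$, which lies in $O(S^{p+2q-1,2q})$ by Theorem~\ref{thm:stable} and Paragraph~\ref{par:stable}. Hence $\Phi(\X)\in O(S^{a,2q})$.

Since $Q\X\simeq\Omega^{2n,n}Q\Sigma^{2n,n}\X$, there is a fiber sequence
\begin{equation}\label{eq:phi}
\fib(\X\to\Omega^{2n,n}\Sigma^{2n,n}\X)\longrightarrow\Phi(\X)\longrightarrow\Omega^{2n,n}\Phi(\Sigma^{2n,n}\X).
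\end{equation}
Applying the first part to $\Sigma^{2n,n}\X\in O(S^{p+2n,q+n})$ gives $\Phi(\Sigma^{2n,n}\X)\in O(S^{a+4n,2q+2n})$. By (W4), the base of \eqref{eq:phi} lies in $O(S^{a+2n,2q+n})$, and its loop space lies in $O(S^{a+2n-1,2q+n})\subset O(S^{a,2q})$. We conclude by rotating \eqref{eq:phi} and applying (W3).
\end{proof}

\subsection{Complements: Whitehead products and optimality}
\begin{proposition}\label{prop:split}
Let $p>q\ge1$ and $\X=S^{p,q}\vee S^{p,q}$. Then $\fib(s_\X)$ does not lie in $O(S^{2q+1,2q+1})$, and $\bpi_{2(p-q)-1}\fib(s_\X)\ne0$.
\end{proposition}
\begin{proof}
The Whitehead product $w:S^{2p-1,2q}\to\X$ has cofiber $S^{p,q}\times S^{p,q}$. Its simplicial suspension is null, so $w$ lifts to $\fib(s_\X)$. Let $\W$ be the fiber of the cup product
\[
K(\Z(q),p)\times K(\Z(q),p)\longrightarrow K(\Z(2q),2p).
\]
It is $S^{2q+1,2q+1}$-null, because motivic cohomology vanishes in negative weights. The two fundamental classes of $\X$ have product zero, so they lift to a pointed map $j:\X\to\W$.

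If $jw$ were null, these classes would extend to classes on $S^{p,q}\times S^{p,q}$ with product zero. But the extensions are unique, since $\widetilde H^{p,q}(S^{2p,2q})=0$, and their product is the nonzero top class. So $jw$ is not null. Hence $\fib(s_\X)\to\W$ is not null, and the lift of $w$ is a nontrivial element of $(\bpi_{2(p-q)-1}\fib(s_\X))_{-2q}(k)$.
\end{proof}

\begin{construction}[The twisted Whitehead product]\label{cons:twisted}
Let $l/k$ be a quadratic field extension, with structure map $f:\Spec l\to\Spec k$, and let $q\ge1$. Consider the Weil restrictions
\[
R=\mathrm R_{l/k}\A^q_l\cong\A^{2q},\qquad R^\circ=\mathrm R_{l/k}(\A^q_l\setminus0)\subset R\setminus0 .
\]
We have $R_l=\A^q_l\times\A^q_l$. The first projection $\pr_1$ is the counit, and the Galois action exchanges the two factors. Put $R'=\{\pr_2\ne0\}\subset R_l$. The \'etale map $R'\to R\setminus0$ is an isomorphism over the complement of $R^\circ$, whose preimage is $\{\pr_1=0\}$. By Nisnevich excision we obtain a map of sheaves on $\Sm_k$
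\[
w_l:R\setminus0\longrightarrow(R\setminus0)/R^\circ\cong R'/\{\pr_1\ne0\}\xrightarrow{\ \pr_1\ }\A^q_l/(\A^q_l\setminus0)=T^q\wedge l_+ .
\]
Choosing a base point in $R^\circ(k)$, we view it as a pointed map $S^{4q-1,2q}\to T^q\wedge l_+$.
\end{construction}

\begin{entry}[Norms]\label{par:norms}
By \cite[\S3]{BHoy}, there is a symmetric monoidal functor $f_\otimes$ from pointed Nisnevich sheaves over $l$ to pointed Nisnevich sheaves over $k$. It preserves sifted colimits and motivic equivalences. It sends $U_+$ to $(\mathrm R_{l/k}U)_+$, and it sends the quotient map $(\A^q_l)_+\to T^q_l$ to the quotient map $R_+\to R/(R\setminus0)\cong T^{2q}$. The units $U\to\mathrm R_{l/k}U_l$ extend by sifted colimits to a monoidal natural transformation
\[
\delta_\ZZ:\ZZ\longrightarrow f_\otimes f^*\ZZ .
\]

For a pointed simplicial set $K$, the space $f_\otimes K$ is the twist of $K\wedge K$ by the Galois action exchanging the factors, and $\delta_K$ is the diagonal. So for $m\ge1$, the space $f_\otimes S^m$ is obtained from the diagonal $S^m$ by attaching one cell $D^j\times\Spec l$ in each dimension $m<j\le2m$. The first of these is attached by the projection $S^m\times\Spec l\to S^m$. Thus, in motivic homology,
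\[
\widetilde H_{m,0}(f_\otimes S^m)=\operatorname{coker}\bigl(CH_0(\Spec l)\to CH_0(\Spec k)\bigr)=\Z/2,
\]
and $\delta_{S^m}$ sends the fundamental class to the generator.
\end{entry}

\begin{proposition}\label{prop:twisted}
The map $\Sigma^\infty w_l$ is zero in $\SH(k)$, but $\Sigma^mw_l$ is not null for any $m\ge0$.
\end{proposition}
\begin{proof}
Put $\X=T^q\wedge l_+$. Let $\epsilon:f^*\X=T^q_l\vee T^q_l\to T^q_l$ be the projection to the summand indexed by the diagonal of $\Spec(l\otimes_kl)$. Then $\epsilon\circ f^*w_l$ is the restriction to $R_l\setminus0$ of
\[
R_l\xrightarrow{\ \pr_1\ }\A^q_l\longrightarrow T^q_l .
\]
Indeed, the two maps agree on $\{\pr_2\ne0\}$ by construction, and both are trivial on $\{\pr_1\ne0\}$. As $R_l$ is contractible, $\epsilon\circ f^*w_l$ is null.

Since $f$ is finite \'etale, $\epsilon$ is adjoint to an equivalence $\Sigma^\infty\X=f_\sharp\Sigma^\infty T^q_l\simeq f_*\Sigma^\infty T^q_l$ (ambidexterity, see \cite{Hoy}). Under it, $\Sigma^\infty w_l$ is adjoint to $\Sigma^\infty(\epsilon\circ f^*w_l)=0$. This proves the first assertion.

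For the second, form the pushout of sheaves of sets $\mathscr C=R\amalg_{R\setminus0}\X$. It is a model for $\cof(w_l)$, with pinch map $c:\mathscr C\to R/(R\setminus0)=T^{2q}$. By the first paragraph, $\pr_1$ and $\epsilon$ glue to a map $u:f^*\mathscr C\to T^q_l$. We claim that
\begin{equation}\label{eq:norm}
f_\otimes(u)\circ\delta_{\mathscr C}=c .
\end{equation}
Both sides are maps of sheaves of sets. The map $R_+\to\mathscr C$ is an epimorphism, since $\pr_1:R'\to\A^q_l$ has a section. So we may check the claim on $R_+$. There it follows from naturality of $\delta$ and the triangle identity $\mathrm R_{l/k}(\pr_1)\circ\delta=\mathrm{id}_R$.

Suppose that $\Sigma^mw_l$ is null; we may assume $m\ge1$. Then $\Sigma^mc$ has a section $r$ in $\Spc(k)_*$. Put
\[
v=\Sigma^mu\circ f^*r:\Sigma^mT^{2q}_l\longrightarrow\Sigma^mT^q_l .
\]
Since $\delta$ is natural and monoidal, \eqref{eq:norm} gives
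\[
f_\otimes(v)\circ\delta_{\Sigma^mT^{2q}}
=f_\otimes(\Sigma^mu)\circ\delta_{\Sigma^m\mathscr C}\circ r
=(\delta_{S^m}\wedge c)\circ r
=\delta_{S^m}\wedge\mathrm{id}_{T^{2q}} .
\]
By Paragraph~\ref{par:norms}, the right side is nonzero on $\widetilde H_{m+4q,2q}$. The left side factors through $f_\otimes S^m\wedge T^{4q}$. The cells of $f_\otimes S^m$ contribute to $\widetilde H_{m+4q,2q}(f_\otimes S^m\wedge T^{4q})$ the motivic cohomology groups $H^{4q+j-m,2q}$ of $k$ or of $l$, with $j\ge m$. These vanish because the degree exceeds the weight. So the left side is zero on $\widetilde H_{m+4q,2q}$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:optimal}
Let $p>q\ge1$ and $a=\min(2p-1,p+2q-1)$. If $p>2q$, assume that $k$ has a quadratic field extension $l$. If $\fib(s_\X)\in O(S^{a',b'})$ for every pointed $\X\in O(S^{p,q})$, then $b'\le2q$ and $a'-b'\le a-2q$.
\end{theorem}
\begin{proof}
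Proposition~\ref{prop:split} gives $b'\le2q$. By Lemma~\ref{lem:connected}, it remains to find $\X$ with $\bpi_{a-2q}\fib(s_\X)\ne0$. For $p\le2q$, Proposition~\ref{prop:split} provides one.

For $p>2q$ we have $a-2q=p-1$; take $\X=S^{p,q}\wedge l_+$. By Proposition~\ref{prop:twisted}, the map $\Sigma^{p-2q}w_l:S^{a,2q}\to\X$ is not null, but it becomes null in $Q\X$. So it lifts to a nontrivial element of $(\bpi_{p-1}\Phi(\X))_{-2q}(k)$. For $n=1$, the base of \eqref{eq:phi} is $p$-connective. Hence $\bpi_{p-1}\fib(s_\X)$ surjects onto $\bpi_{p-1}\Phi(\X)\ne0$.
\end{proof}

\section{Applications}
In this section, we spell out the consequences for homotopy sheaves, complete the proof of Theorem~\ref{intro:stable}, and prove Theorem~\ref{intro:murthy}.

\subsection{Homotopy sheaves and stabilization in weight one}
\begin{cor}
Let $p>q\ge1$ and $r=\min(2(p-q)-1,\,p-1)$. For pointed $\X\in O(S^{p,q})$, the map $\bpi_i\X\to\bpi_iQ\X$ is an isomorphism for $i<r$ and an epimorphism for $i=r$. In particular, in every characteristic, the sheaves $\bpi_i(\A^d\setminus0)$ are $\pone$-stable for $i\le2d-4$.
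\end{cor}
\begin{proof}
Combine Theorem~\ref{thm:main} and Lemma~\ref{lem:connected}.
\end{proof}

\begin{cor}\label{cor:weightone}
If $E\in\SHS(k)$ is connective and $1$-effective, then $\bpi_0E\to\bpi_0\omega^\infty\sigma^\infty E$ is an epimorphism. If $l/k$ is a quadratic field extension and $E=\Sigma^\infty_{S^1}\Gm\wedge l_+$, it is not a monomorphism. For such $k$, the functor $\sigma^\infty$ does not induce an equivalence between the hearts of the categories of $1$-effective spectra.
\end{cor}
\begin{proof}
The first assertion follows from Theorem~\ref{thm:stable}. Take $q=1$ in Proposition~\ref{prop:twisted}. Since $S^{3,2}$ is compact, $\Sigma^\infty_{S^1}w_l\ne0$. Its simplicial desuspension is a nonzero element of $(\bpi_0E)_{-2}(k)$ that dies in $\SH(k)$. This proves the second assertion.

The functor $\omega^\infty$ is $t$-exact on $1$-effective spectra \cite[Proposition 3.2.12]{ABH}. So an equivalence of hearts would make $E\to\omega^\infty\sigma^\infty E$ an isomorphism after truncation to the heart. That truncation has $1$-connective fiber, and therefore does not change $\bpi_0$. This contradicts the second assertion.
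\end{proof}

\begin{rem}\label{rem:real}
The statement recorded as \cite[Theorem 2.2.31]{ABH}, and attributed there to unpublished work of Morel, says that $[\pone,\pone\wedge l_+]$ is the same in $\SHS(k)$ and in $\SH(k)$. The unconditional results of \cite{ABH} do not use it. One can see directly that, in this form, it fails for $\mathbb C/\mathbb R$.

Relative singular homology $U\mapsto H_*(U(\mathbb C),U(\mathbb R))$ is $\A^1$-invariant and satisfies Nisnevich excision, so it extends to $\SHS(\mathbb R)$. The collapse map $\pone\to\pone\wedge\mathbb C_+$ at the point $t^2+1=0$ induces an isomorphism $\Z^2\to\Z^2$ on $H_2$, with one summand for each hemisphere. The Galois automorphism of the target exchanges the summands, so it changes the $S^1$-stable class of this map. But it acts trivially on the $\pone$-stable group $GW(\mathbb C)=\Z$.
\end{rem}

\subsection{Murthy's conjecture in all characteristics}
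From now on $k$ is algebraically closed. If $\Gm$ acts on a sheaf $\M$ and $L$ is a line bundle, we write $\M(L)$ for the twisted sheaf. We need two vanishing statements. The first rests on the divisibility of zero cycles, which is also used in \cite{AF1,AF2}.

\begin{lem}\label{lem:top}
Let $X$ be a smooth affine variety of dimension $n\ge2$. Let $\M$ be a strictly $\A^1$-invariant sheaf with an action of $\Gm$ in which squares act trivially. If $\M_{-n}(k)$ is a torsion group, then $H^n(X,\M(L))=0$ for every line bundle $L$.
\end{lem}
\begin{proof}
We use the Rost--Schmid resolution \cite[Chapter 5]{Mo3}. It shows that $H^n(X,\M(L))$ is generated by classes supported at closed points. By Bertini's theorem, each closed point lies on a smooth connected closed curve $C\subset X$.

The subcomplex supported on $C$ is, up to a shift, the resolution on $C$ of $\mathbf N=\M_{1-n}$ with two twists. One is by $L|_C$, through the given action. The other is by the determinant of the normal bundle, through $\Gm\to\mathbf{GW}^\times$. Squares act trivially in both cases. The group $\Pic(C)$ is divisible, being a quotient of the group of $k$-points of a Jacobian. So both line bundles are squares and both twists are trivial. It therefore suffices to show that $H^1(C,\mathbf N)=0$.

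We have $\M_{-n}(k)=\mathbf N_{-1}(k)=\mathrm{Hom}(\K^{MW}_1,\mathbf N)$ \cite[Theorem 3.37]{Mo3}. This gives a map
\[
H^1(C,\K^{MW}_1)\otimes\M_{-n}(k)\longrightarrow H^1(C,\mathbf N).
\]
It is surjective, because every closed point of $C$ has residue field $k$. Since $GW(k)=\Z$, we have $H^1(C,\K^{MW}_1)=\Pic(C)$. The tensor product of a divisible group and a torsion group is zero.
\end{proof}

\begin{lem}\label{lem:subtop}
If $X$ is a smooth affine variety of dimension $n\ge3$, then $H^{n-1}(X,\K^M_n/2)=0$.
\end{lem}
\begin{proof}
Write $\mathbf H^j$ for the cohomology sheaves of $\Z/2(n)$. They vanish for $j>n$, and $\mathbf H^n=\K^M_n/2$. Also $(\mathbf H^{n-1})_{-n}=0$, so $H^n(X,\mathbf H^{n-1})=0$. The hypercohomology spectral sequence thus identifies our group with $H^{2n-1}(X,\Z/2(n))$.

Over an algebraically closed field, the complex of zero cycles satisfies \'etale descent \cite[Theorem 3.1]{Ge}. So this group equals $H^{2n-1}_{\et}(X,\Z/2(n))$. In characteristic different from $2$, it vanishes because $X$ is affine and $2n-1>n$.

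In characteristic $2$, it equals $H^{n-1}_{\et}(X,\Omega^n_{\log})$ by \cite{GL}. The Cartier operator gives an exact sequence of \'etale sheaves $0\to\Omega^n_{\log}\to\Omega^n_X\to\Omega^n_X\to0$. As $X$ is affine, the cohomology of $\Omega^n_{\log}$ vanishes in degrees $\ge2$.
\end{proof}

\begin{theorem}[Murthy's conjecture]\label{thm:murthy}
Let $k$ be any algebraically closed field, $X$ a smooth affine $k$-variety of dimension $d+1\ge2$, and $\mathscr E$ a vector bundle of rank $d$ on $X$. Then $\mathscr E$ has a trivial rank $1$ summand if and only if $c_d(\mathscr E)=0$ in $CH^d(X)$.
\end{theorem}
\begin{proof}
Necessity and the case $d=1$ are clear. Assume that $d\ge2$ and $c_d(\mathscr E)=0$. By \cite[Theorem 1]{AHW1}, we must lift the classifying map of $\mathscr E$ in the fiber sequence
\[
\A^d\setminus0\longrightarrow BGL_{d-1}\longrightarrow BGL_d .
\]
The fiber is $(d-1)$-connective, with $\bpi_{d-1}=\K^{MW}_d$ \cite[Theorem 6.40]{Mo3}. A unit $u\in\Gm=\bpi_1BGL_{d-1}$ acts on it by $\mathrm{diag}(u,1,\dots,1)$, a pointed map of degree $\langle u\rangle$. So squares act trivially on its homotopy sheaves. As in \cite[\S6]{AF2}, the Moore--Postnikov tower gives two obstructions,
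\[
e(\mathscr E)\in H^d(X,\K^{MW}_d(\det\mathscr E))\quad\text{and}\quad
o_2\in H^{d+1}(X,\bpi_d(\A^d\setminus0)(\det\mathscr E)).
\]

The image of the universal class $e$ in $H^d(BGL_d,\K^M_d)=CH^d(BGL_d)$ vanishes on $BGL_{d-1}$. It is therefore a multiple of $c_d$, and $e(\mathscr E)$ maps to zero in $CH^d(X)$. Let $\mathbf I^j$ denote the unramified powers of the fundamental ideal. There are exact sequences
\[
0\to\mathbf I^{j+1}\to\K^{MW}_j\to\K^M_j\to0,\qquad
0\to\mathbf I^{j+1}\to\mathbf I^j\to\K^M_j/2\to0;
\]
see \cite{Mo1}, and \cite{Ca} for characteristic $2$. Hence $e(\mathscr E)$ comes from $H^d(X,\mathbf I^{d+1}(\det\mathscr E))$.

By the Tsen--Lang theorem, $(d+2)$-fold Pfister forms over fields of transcendence degree $d+1$ over $k$ are isotropic. So $\mathbf I^{d+2}$ vanishes on $X$, and $\mathbf I^{d+1}(\det\mathscr E)=\K^M_{d+1}/2$ there. By Lemma~\ref{lem:subtop}, we get $e(\mathscr E)=0$.

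Over a field that is not formally real, the fundamental class $\A^d\setminus0\to K(\Z(d),2d-1)$ is a rational equivalence \cite[Theorem 5.3.3]{AFH1}. Hence $\bpi_i(\A^d\setminus0)_{-j}\otimes\Q=0$ for $j>d$; see also \cite[Proposition 2.2.4]{AFH2}. In particular, $\bpi_d(\A^d\setminus0)_{-d-1}(k)$ is torsion. By Lemma~\ref{lem:top}, the group containing $o_2$ is zero. So the lift exists.
\end{proof}

\end{document}
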